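\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M_n}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mob}{Mob}

\title{The second eigenvalue of random regular digraphs of arbitrary degree and matrices with exchangeable rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
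We prove that, with high probability, every nontrivial eigenvalue of a uniformly random $d$-regular digraph on $n$ vertices (loops allowed) has modulus at most $(1+o(1))\sqrt{d(1-d/n)}$, uniformly in $1\le d\le n-1$. The constant is optimal when $\min(d,n-d)\to\infty$. Earlier proofs of this bound require $d=n^{o(1)}$. We derive it from results on matrices with exchangeable rows and constant row sums, which assume neither sparsity nor independence. These results also bound the second eigenvalue of a sum of any number of random permutation matrices, of a random Markov matrix with only two moments, and of a uniformly random doubly stochastic matrix. The proof has two parts. Moments of traces of fixed length are expanded in homomorphism sums of glued closed walks. The coefficients of the characteristic polynomial are bounded at all orders by Schur orthogonality.
\end{abstract}

\maketitle

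\section{Introduction}

\subsection{Spectral gaps of random regular digraphs}
The second eigenvalue of a random regular graph is a basic quantity in the study of expanders and random walks. For undirected graphs, its leading order was found by Friedman \cite{Fri} for fixed degree, and in \cite{BHKY,Sar,He} for growing degrees.

Less is known for directed graphs. Let $A_n$ be uniformly distributed on the $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums equal to $d$. This is the adjacency matrix of a random $d$-regular digraph, with loops allowed. Remove one copy of the trivial eigenvalue $d$, and let $\lambda_2(A_n)$ be a remaining eigenvalue of largest modulus. Cook \cite{Cook} and Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} proved that, for growing $d\le n/2$, all but $o(n)$ eigenvalues fill the disc of radius $\sqrt{d(1-d/n)}$. The directed analogue of Friedman's theorem is the statement that no nontrivial eigenvalue escapes:
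\begin{equation}\label{eq:goal}
|\lambda_2(A_n)|\le(1+o(1))\sqrt{d(1-d/n)}\qquad\text{with high probability.}
\end{equation}

Coste \cite{Cos} proved \eqref{eq:goal} for fixed $d$. The theorem of Bordenave, Qiu and Zhang \cite{BQZ} on sparse bistochastic matrices with exchangeable rows gives it when $\log d=o(\sqrt{\log n})$. Coste, Lambert and Zhu \cite{CLZ} treated the sum of $d$ independent permutation matrices for slowly growing $d=n^{o(1)}$. Recent work on bounded degrees concerns lower bounds \cite{BZ,CZ} and the limiting spectral distribution \cite{HH}. For larger degrees, bounds of order $\sqrt d$ follow from estimates on the second singular value \cite{CGJ,TY}. They cannot give \eqref{eq:goal}, since that singular value is larger by a factor of about two. To our knowledge, \eqref{eq:goal} has remained open for $d=n^{\alpha}$ with any $\alpha\in(0,1)$, and for $d$ proportional to $n$.

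\subsection{Trace fluctuations and the spectral radius}
Zhu and Zhu \cite{ZZ} determined the fluctuations of traces of inhomogeneous random graphs in all sparsity regimes. They write a covariance of traces as a sum over the ways of gluing two closed walks, and evaluate each gluing as a homomorphism density of the variance profile. After centering, only a few gluings survive. We apply this idea with a deterministic matrix in place of the variance profile and a random permutation as the only source of randomness.

Traces of fixed length do not control extreme eigenvalues on their own. Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG} showed that they do so once the polynomial $\det(I-zX)$ is known to be tight in the unit disc, and \cite{CLZ} follows this strategy. Tightness involves minors of all sizes up to $n$, which are hard to estimate in a uniformly random regular digraph of large degree.

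We obtain tightness from symmetry. Permuting the rows of $A_n$ does not change its law, and the exterior powers of the standard representation of the symmetric group are irreducible. Schur orthogonality then gives the second moment of every coefficient of the characteristic polynomial exactly. This irreducibility was used by Hall, Puder and Sawin \cite{HPS} to study expected characteristic polynomials, extending the quadrature method of Marcus, Spielman and Srivastava \cite{MSS}. The corresponding second moment formula for Haar unitary matrices is contained in the work of Fyodorov and Khoruzhenko \cite{FK}.

\subsection{Contribution of this paper}
Table~\ref{tab:summary} lists the ensembles that we treat.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
Matrix & Range & Asymptotic bound on $|\lambda_2|$ & Result\\ \hline
Uniform regular digraph & $1\le d\le n-1$ & $\sqrt{d(1-d/n)}$ & Theorem~\ref{thm:digraph}\\ \hline
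Sum of $d$ permutations & any $d\ge1$ & $\sqrt d$ & Theorem~\ref{thm:other}(1)\\ \hline
Normalized i.i.d.\ weights & finite variance & $\varsigma/(\mu\sqrt n)$ & Theorem~\ref{thm:other}(2)\\ \hline
Uniform doubly stochastic & & $1/\sqrt n$ & Theorem~\ref{thm:other}(3)\\ \hline
\end{tabular}
\medskip
\caption{Bounds on the second eigenvalue, each up to a factor $1+o(1)$. In the third row, $\mu$ and $\varsigma^2$ are the mean and variance of the weights.}\label{tab:summary}
\end{table}

\subsubsection{Regular digraphs of every degree}
Theorem~\ref{thm:digraph} proves \eqref{eq:goal} for all $d$, with relative error at most $(\log n)^{-3/5}$. The bound is attained whenever $d$ and $n-d$ tend to infinity.

\subsubsection{Matrices with exchangeable rows}
Theorem~\ref{thm:general} bounds the spectral radius by the larger of two quantities: the normalized Hilbert--Schmidt norm, and the level exceeded by only $o(n)$ entries. This is the form of the bound in \cite{BQZ}, without the assumptions of sparsity and nonnegativity.

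\subsubsection{The limiting characteristic polynomial}
When the entries are real and small, Theorem~\ref{thm:clt} identifies the limit of the characteristic polynomial. It agrees with the limit for i.i.d.\ real entries in \cite{BCG}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up the notation and tools, and Section~\ref{sec:main} states the theorems. The general theorems are proved in Section~\ref{sec:general} and applied to the four ensembles in Section~\ref{sec:models}. Three auxiliary lemmas are proved in Appendix~\ref{sec:appendix}.

\subsubsection*{Notation}
We write $\one$ for the all-ones vector, $J=\one\one^T$ and $\Pi=I-J/n$. The spectral radius, operator norm and Hilbert--Schmidt norm of $X$ are $\rho(X)$, $\|X\|$ and $\|X\|_{\HS}$. Norms of rows and columns are Euclidean. We put $(n)_j=n(n-1)\cdots(n-j+1)$.

\section{Permutation matrices and homomorphism sums}\label{sec:prelim}

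\begin{definition}[Centered matrices]
Let $\cM$ be the space of complex $n\times n$ matrices whose row and column sums all vanish. For any $n\times n$ matrix $X$, put
\[
\sigma(X)=\frac{\|X\|_{\HS}}{\sqrt n},\qquad \gamma(X)=\frac{1+\|X\|}{\sqrt n}.
\]
For $K\ge1$, we call $X\in\cM$ \emph{$K$-bounded} if its entries have modulus at most $1$ and its rows and columns have norm at most $K$.
\end{definition}

Suppose $Q\one=\theta\one$, and let $V=\one^\perp$. Then $Q$ is block triangular with respect to $\mathbb C\one\oplus V$. Its eigenvalues are $\theta$ and those of $\Pi Q\Pi$ on $V$. Thus
\begin{equation}\label{eq:reduce}
|\lambda_2(Q)|=\rho(\Pi Q\Pi),\qquad \Pi Q\Pi\in\cM .
\end{equation}
Since $\Pi$ commutes with permutation matrices, $\Pi Q\Pi$ has exchangeable rows whenever $Q$ does.

Throughout, $P$ is a uniformly random permutation matrix, independent of everything else, and $\E_P$ denotes expectation over $P$ only. For $X\in\cM$, define
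\[
q_X(z)=\det(I-zPX)=\sum_{k=0}^{n-1}c_k(X)z^k,\qquad T_k(X)=\tr (PX)^k .
\]
Near the origin,
\begin{equation}\label{eq:newton}
q_X(z)=\exp\Big(-\sum_{k\ge1}T_k(X)\frac{z^k}{k}\Big).
\end{equation}
In particular, $T_k$ is a polynomial in $c_1,\dots,c_k$ that does not depend on $n$, and conversely.

We use two standard facts from representation theory.

\begin{lemma}[{\cite[Lecture 2 and Proposition 3.12]{FH}}]\label{lem:rep}
\leavevmode
\begin{enumerate}
\item If $U$ is an irreducible unitary representation of dimension $D$ of a finite group, and $g$ is uniform in the group, then $\E|\tr(U(g)M)|^2=\|M\|_{\HS}^2/D$ for every $D\times D$ matrix $M$.
\item For $0\le k\le n-1$, the permutation matrices act irreducibly on the exterior power $\Lambda^kV$.
\end{enumerate}
\end{lemma}

The next definition takes the place of the homomorphism densities in \cite{ZZ}.

\begin{definition}[Homomorphism sums]
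A \emph{pattern} $\Gamma$ is a bipartite multigraph without isolated vertices. Its two vertex classes are called row vertices and column vertices, and each edge $e$ is marked as plain or conjugate. Let $X^{e}$ be $X$ for a plain edge and the entrywise conjugate $\overline X$ otherwise. Define
\[
\hom(\Gamma,X)=\sum_{\phi:V(\Gamma)\to[n]}\ \prod_{e=uw\in E(\Gamma)}X^{e}_{\phi(u)\phi(w)},
\]
where $u$ denotes the row vertex of $e$ and $w$ its column vertex.
\end{definition}

The following lemma converts a bound on finitely many traces into a bound on the spectral radius. It is a quantitative substitute for the use of Hurwitz's theorem in \cite{BCG}, and is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:zero}
Let $Y$ be a square matrix, $r>0$, $A\ge1$, and let $L\ge 1$ be an integer. If
\[
\max_{|z|\le r}|\det(I-zY)|\le e^A\qquad\text{and}\qquad\sum_{k=1}^L|\tr Y^k|\frac{r^k}{k}\le A,
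\]
then $\rho(Y)\le r^{-1}e^{3A/L}$.
\end{lemma}

\section{Main results}\label{sec:main}

We consider random matrices $X_n\in\cM$ under the following assumptions.

\begin{assumption}[Exchangeable rows]\label{as:exch}
The matrices $PX_n$ and $X_n$ have the same law, and $\sigma(X_n)\to1$ in probability.
\end{assumption}

\begin{assumption}[No concentration of mass]\label{as:mass}
We have $\|X_n\|/\sqrt n\to0$ in probability. Moreover, if $R_1,\dots,R_{2n}$ are the norms of the rows and columns of $X_n$, then for every $\eta>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\P\Big(\frac1n\sum_{i:\,R_i>K}R_i^2>\eta\Big)=0 .
\]
\end{assumption}

\begin{assumption}[Entries at level $b$]\label{as:entry}
For a given $b\ge0$ and every $\delta>0$,
\[
\frac1n\#\{(i,j):|(X_n)_{ij}|>b+\delta\}\to0\qquad\text{in probability.}
\]
\end{assumption}

The quantities in these assumptions do not change when the rows are permuted. The theorems below therefore apply to any deterministic sequence of matrices that meets the size conditions, after its rows have been permuted at random.

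\subsection{Matrices with exchangeable rows}

\begin{theorem}[Spectral radius]\label{thm:general}
Under Assumptions~\ref{as:exch}, \ref{as:mass} and \ref{as:entry}, for every $\varepsilon>0$,
\[
\P\big(\rho(X_n)>\max(1,b)+\varepsilon\big)\to0 .
\]
\end{theorem}

Under uniform hypotheses we obtain a rate.

\begin{theorem}[Spectral radius, with a rate]\label{thm:rate}
Fix $K\ge1$ and $\kappa\in(0,1/2)$. There is $C=C(K,\kappa)$ such that the following holds for $n\ge 2$. If $X\in\cM$ is deterministic and $K$-bounded, with $\sigma(X)\le1$ and $\|X\|\le n^{1/2-\kappa}$, then
\[
\P\big(\rho(PX)>1+(\log n)^{-3/5}\big)\le C(\log n)^{-1/40}.
\]
\end{theorem}

\begin{theorem}[Gaussian fluctuations]\label{thm:clt}
Let $X_n$ be real and satisfy Assumptions~\ref{as:exch}, \ref{as:mass} and \ref{as:entry} with $b=0$. Let $g_1,g_2,\dots$ be independent standard real Gaussian variables. Then, in law for locally uniform convergence in the open unit disc,
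\[
\det(I-zX_n)\to\sqrt{1-z^2}\,\exp\Big(-\sum_{k\ge1}g_k\frac{z^k}{\sqrt k}\Big).
\]
If $f(w)=\sum_{k\ge1}f_kw^k$ has radius of convergence greater than $1$, then in law
\[
\sum_{i=1}^nf(\lambda_i(X_n))\to\sum_{k\ge1}f_k\big(\sqrt k\,g_k+1_{\{k\text{ even}\}}\big).
\]
\end{theorem}

\begin{remark}[Large entries create outliers]
The number $b$ cannot be removed from Theorem~\ref{thm:general}. Let $X$ be block diagonal, with $\lfloor n/8\rfloor$ blocks $\sqrt2\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ and zeros elsewhere. Then $\sigma(X)\to1$ and $\|X\|=2\sqrt2$. Suppose that $i,i'$ index a block, that $P$ fixes $i$, and that row $i'$ of $PX$ is zero. Then $\sqrt2$ is an eigenvalue of $PX$. The number of such $i$ has mean $3/16+o(1)$ and second moment at most $2$. Hence $\rho(PX)\ge\sqrt2$ with probability bounded away from zero.
\end{remark}

\begin{remark}[Comparison with \cite{BQZ}]
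The bound in \cite{BQZ} for a bistochastic matrix $Q$ has relative error of order $\log\Delta/\sqrt{\log n}$, where $\Delta$ is the largest number of nonzero entries in a row of $Q^TQ$. No such parameter enters Theorems~\ref{thm:general} and~\ref{thm:rate}. On the other hand, the failure probability in \cite{BQZ} is polynomially small, and ours is not.
\end{remark}

\subsection{Regular digraphs}

\begin{theorem}[Second eigenvalue of a regular digraph]\label{thm:digraph}
Let $A_n$ be uniformly distributed on the $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums $d$.
\begin{enumerate}
\item There is an absolute constant $C$ such that, for all $1\le d\le n-1$,
\[
\P\Big(|\lambda_2(A_n)|>\big(1+(\log n)^{-3/5}\big)\sqrt{d(1-d/n)}\Big)\le C(\log n)^{-1/40}.
\]
\item If $\min(d,n-d)\to\infty$, then
\[
\frac{|\lambda_2(A_n)|}{\sqrt{d(1-d/n)}}\to1\qquad\text{in probability},
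\]
and the conclusions of Theorem~\ref{thm:clt} hold for $X_n=(A_n-\frac dnJ)/\sqrt{d(1-d/n)}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
Loops are allowed, as in \cite{Cook,LLTTY}. Forbidding them destroys the exchangeability of the rows, and we do not treat the loopless model with growing degree. The lower bound in part (2) is taken from the circular law. We do not expect the exponents in part (1) to be optimal.
\end{remark}

\subsection{Other matrices with constant row sums}

\begin{theorem}\label{thm:other}
Fix $\varepsilon>0$. Each of the following bounds holds with probability tending to one.
\begin{enumerate}
\item Let $S_n$ be the sum of $d$ independent uniform permutation matrices, where $d=d(n)\ge1$ is arbitrary. Then $|\lambda_2(S_n)|\le(1+\varepsilon)\sqrt d$.
\item Let $\xi_{ij}\ge0$ be i.i.d., with a fixed law of mean $\mu$ and variance $\varsigma^2\in(0,\infty)$. Let $(Q_n)_{ij}=\xi_{ij}/\sum_{l\le n}\xi_{il}$, where a row with zero sum is replaced by $\one^T/n$. Then $\sqrt n\,|\lambda_2(Q_n)|\le\varsigma/\mu+\varepsilon$.
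\item Let $M_n$ be uniformly distributed on the polytope of $n\times n$ doubly stochastic matrices. Then $\sqrt n\,|\lambda_2(M_n)|\le1+\varepsilon$.
\end{enumerate}
\end{theorem}

The empirical spectral distribution of $\sqrt nQ_n$ tends to the uniform law on the disc of radius $\varsigma/\mu$ when $\xi_{11}$ has a bounded density \cite{BCC}. That of $\sqrt n(M_n-J/n)$ tends to the uniform law on the unit disc \cite{Ngu}. In these cases Theorem~\ref{thm:other} gives $\sqrt n|\lambda_2(Q_n)|\to\varsigma/\mu$ and $\sqrt n|\lambda_2(M_n)|\to1$ in probability.

\section{Proofs for matrices with exchangeable rows}\label{sec:general}

\subsection{Coefficients of the characteristic polynomial}

\begin{prop}\label{prop:coef}
Let $X\in\cM$, and let $s_1,\dots,s_{n-1}$ be the singular values of its restriction to $V$. Write $e_k$ for the $k$-th elementary symmetric polynomial. For $0\le k\le n-1$,
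\[
\E_P|c_k(X)|^2=\frac{e_k(s_1^2,\dots,s_{n-1}^2)}{\binom{n-1}{k}}\le e\,\sigma(X)^{2k}.
\]
Consequently, if $r\sigma(X)<1$, then
\begin{equation}\label{eq:tight}
\E_P\max_{|z|\le r}|q_X(z)|\le\frac{\sqrt e}{1-r\sigma(X)} .
\end{equation}
\end{prop}

\begin{proof}
Both $P$ and $X$ preserve $V$, and $X\one=0$. Hence
\[
c_k(X)=(-1)^k\tr\big(\Lambda^k(P|_V)\,\Lambda^k(X|_V)\big).
\]
The singular values of $\Lambda^k(X|_V)$ are the products $s_{i_1}\cdots s_{i_k}$ with $i_1<\dots<i_k$. The identity now follows from Lemma~\ref{lem:rep}. By Maclaurin's inequality, the ratio is at most
\[
\Big(\frac{s_1^2+\dots+s_{n-1}^2}{n-1}\Big)^k=\Big(\frac n{n-1}\Big)^k\sigma(X)^{2k}\le e\,\sigma(X)^{2k}.
\]
For \eqref{eq:tight}, bound the maximum by $\sum_k|c_k(X)|r^k$.
\end{proof}

Proposition~\ref{prop:coef} holds on the whole linear space $\cM$. It therefore implies continuity in $X$, uniformly in $n$.

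\begin{cor}[Stability of traces]\label{cor:stable}
Let $X_n,X_n'\in\cM$ be random and jointly independent of $P$. Suppose that $\sigma(X_n)$ is bounded in probability and $\sigma(X_n-X_n')\to0$ in probability. Then $T_k(X_n)-T_k(X_n')\to0$ in probability for every fixed $k$.
\end{cor}

\begin{proof}
Let $X,X'\in\cM$ be deterministic, with $\delta=\sigma(X-X')\in(0,1]$. The function $t\mapsto c_k(X+t(X'-X))$ is a polynomial of degree at most $k$. At each point of the circle $|t|=1/\delta$, its $L^2$ norm over $P$ is at most $\sqrt e(\sigma(X)+1)^k$. By Cauchy's formula, the coefficient of $t^j$ has $L^2$ norm at most $\sqrt e(\sigma(X)+1)^k\delta^j$. Summing over $1\le j\le k$ gives
\[
\big(\E_P|c_k(X')-c_k(X)|^2\big)^{1/2}\le k\sqrt e\,(\sigma(X)+1)^k\,\delta .
\]
Thus $c_k(X_n')-c_k(X_n)\to0$ in probability. Each $c_k(X_n)$ is bounded in probability, and $T_k$ is a fixed polynomial in $c_1,\dots,c_k$.
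\end{proof}

\subsection{Joint moments of traces}
We first estimate the contribution of one pattern.

\begin{lemma}\label{lem:hom}
Let $X\in\cM$ be $K$-bounded, and let $\Gamma$ be a pattern with $v$ vertices and $s$ edges. Then $|\hom(\Gamma,X)|\le K^{2s}n^{v/2}$. If some component of $\Gamma$ has more than two vertices, then
\[
|\hom(\Gamma,X)|\le K^{2s}\gamma(X)\,n^{v/2}.
\]
\end{lemma}

\begin{proof}
Homomorphism sums multiply over components, so we may assume that $\Gamma$ is connected. If a vertex has degree one, the sum over its label vanishes because $X\in\cM$. Assume that all degrees are at least two.

Let $v_1$ and $v_2$ be the numbers of row and column vertices. After transposing $X$ if necessary, $v_1\le v_2\le s/2$. Fix the labels $\phi(u)$ of the row vertices. The sum over the remaining labels is the product, over the column vertices $w$, of
\[
h_w=\sum_{l=1}^n\ \prod_{e=uw}X^e_{\phi(u)l}.
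\]
Apply the Cauchy--Schwarz inequality to two factors and bound the others by $1$. This gives $|h_w|\le K^2$, so that
\begin{equation}\label{eq:crude}
|\hom(\Gamma,X)|\le K^{2v_2}n^{v_1}.
\end{equation}
The first assertion follows. So does the second when $v_1<v_2$, since $n^{-1/2}\le\gamma(X)$.

It remains to consider $v_1=v_2\ge2$. By connectivity, some column vertex $w$ has two distinct neighbors. We bound the average of $|h_w|$ over the row labels.

\smallskip
\textbf{Case 1: some row vertex $u$ is joined to $w$ by exactly one edge $e$.}
Then $h_w=(X^ey)_{\phi(u)}$, where the vector $y$ does not depend on $\phi(u)$. It is an entrywise product of one or more rows of $X$ or $\overline X$, so $\|y\|\le K$. The average of $|h_w|$ over $\phi(u)$ is at most $\|X^ey\|/\sqrt n\le K\gamma(X)$.

\smallskip
\textbf{Case 2: every neighbor of $w$ is joined to it by at least two edges.}
For distinct neighbors $u,u'$ we have $|h_w|\le\sum_l|X_{\phi(u)l}|^2|X_{\phi(u')l}|^2$. The average over $\phi(u)$ and $\phi(u')$ is at most $n(K^2/n)^2\le K^4\gamma(X)$.

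\smallskip
In both cases \eqref{eq:crude} improves by a factor $K^2\gamma(X)$. Since $2v_2+2\le2s$, the lemma follows.
\end{proof}

Consider a product $\mathcal T$ of $t$ factors, the $a$-th of which is $T_{k_a}(X)$ or its complex conjugate. Let $S$ be a set of $s=k_1+\dots+k_t$ \emph{slots}, and let $\tau$ be a permutation of $S$ with one cycle of length $k_a$ for each factor. Put $X^x=\overline X$ if the slot $x$ belongs to a conjugated factor, and $X^x=X$ otherwise. Call a partition of $S$ \emph{invariant} if $\tau$ permutes its blocks. For $B\subseteq S$, let
\[
m_B=\frac1n\sum_{i,j}\prod_{x\in B}X^x_{ij}.
\]
Note that $m_B=0$ when $|B|=1$.

\begin{prop}\label{prop:moments}
If $X\in\cM$ is $K$-bounded and $s\le n/2$, then
\[
\Big|\E_P\mathcal T-\sum_{\alpha\ \mathrm{invariant}}\ \prod_{B\in\alpha}m_B\Big|\le(2Ks)^{6s}\gamma(X).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: Expansion over gluings.}
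Writing out the traces as closed walks gives
\[
\mathcal T=\sum_{i,j\in[n]^S}\ \prod_{x\in S}P_{i_xj_x}X^x_{j_x\,i_{\tau(x)}} .
\]
Let $\ker i$ be the partition of $S$ into the level sets of $i$, and let $|\alpha|$ be the number of blocks of a partition $\alpha$. The expectation of $\prod_xP_{i_xj_x}$ is $1/(n)_{|\alpha|}$ if $\ker i=\ker j=\alpha$, and it vanishes if the two kernels differ.

We use M\"obius inversion on partitions, as is standard for permutation-invariant matrices (see \cite{Male}). Write $\beta\ge\alpha$ when every block of $\alpha$ lies in a block of $\beta$. Then
\[
1_{\{\ker i=\alpha\}}=\sum_{\beta\ge\alpha}\Mob(\alpha,\beta)\,1_{\{\ker i\ge\beta\}},
\]
where $\Mob(\alpha,\alpha)=1$ and $|\Mob(\alpha,\beta)|\le s!$. Applying this to both $j$ and $i$ yields
\begin{equation}\label{eq:expansion}
\E_P\mathcal T=\sum_\alpha\ \sum_{\beta,\beta'\ge\alpha}\frac{\Mob(\alpha,\beta)\Mob(\alpha,\beta')}{(n)_{|\alpha|}}\hom(\Gamma_{\beta,\beta'},X).
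\end{equation}
The row vertices of $\Gamma_{\beta,\beta'}$ are the blocks of $\beta$, and its column vertices are the blocks of $\beta'$. Each slot $x$ contributes an edge, marked according to $X^x$, from the $\beta$-block of $x$ to the $\beta'$-block of $\tau(x)$.

\smallskip
\textbf{Step 2: The surviving gluings.}
The pattern $\Gamma_{\beta,\beta'}$ has $|\beta|+|\beta'|\le2|\alpha|$ vertices, with equality only if $\beta=\beta'=\alpha$. Also $(n)_{|\alpha|}\ge2^{-s}n^{|\alpha|}$. By Lemma~\ref{lem:hom}, a term of \eqref{eq:expansion} has modulus at most $2^ss^{2s}K^{2s}\gamma(X)$, unless $\beta=\beta'=\alpha$ and every component of $\Gamma_{\alpha,\alpha}$ has two vertices. There are at most $s^{3s}$ terms.

The condition on the components says that $\tau(B)$ is a block for each block $B$, that is, $\alpha$ is invariant. In this case the term equals
\[
\frac{n^{|\alpha|}}{(n)_{|\alpha|}}\prod_{B\in\alpha}m_B .
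\]
There are at most $s^s$ such terms. In each, the product has modulus at most $K^{2s}$, and the prefactor differs from $1$ by at most $2^ss^2/n$. The total error is at most
\[
2^sK^{2s}(s^{5s}+s^{s+2})\gamma(X)\le(2Ks)^{6s}\gamma(X).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:second}
If $X\in\cM$ is $K$-bounded, $\sigma(X)\le1$ and $k\le n/4$, then
\[
\E_P|T_k(X)|^2\le k(5+\log k)+(4Kk)^{12k}\gamma(X).
\]
\end{cor}

\begin{proof}
Here $|m_B|\le1$ for every $B$, and $S$ consists of two cycles of length $k$. It suffices to count the invariant partitions. On each cycle, such a partition restricts to the residue classes modulo a divisor of $k$.

Since $k$ has at most $2\sqrt k$ divisors, there are at most $4k$ invariant partitions in which no block meets both cycles. If one block meets both cycles, then all blocks do. The two divisors then have a common value $\ell$, and the residue classes can be matched in $\ell$ ways. This gives $\sum_{\ell\mid k}\ell\le k(1+\log k)$ further partitions.
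\end{proof}

\subsection{Proof of Theorem~\ref{thm:rate}}
We may assume that $n$ is large in terms of $K$ and $\kappa$. Set
\[
\varepsilon=\tfrac13(\log n)^{-3/5},\qquad r=1-\varepsilon,\qquad A=(\log n)^{1/3},\qquad L=\Big\lfloor\frac{\kappa\log n}{13\log\log n}\Big\rfloor .
\]
For $k\le L$, the last term in Corollary~\ref{cor:second} is at most $2(\log n)^{12L}n^{-\kappa}\le1$. Therefore
\[
\E_P\sum_{k\le L}|T_k(X)|\frac{r^k}k\le\sqrt{6+\log L}\,\sum_{k\ge1}\frac{r^k}{\sqrt k}=O\big((\log n)^{3/10}\sqrt{\log\log n}\big).
\]
By \eqref{eq:tight}, $\E_P\max_{|z|\le r}|q_X(z)|\le\sqrt e/\varepsilon$. Markov's inequality shows that both hypotheses of Lemma~\ref{lem:zero} hold for $Y=PX$, except with probability $O((\log n)^{-1/40})$. Since $A/L=o(\varepsilon)$, the lemma gives $\rho(PX)\le r^{-1}e^{3A/L}\le1+3\varepsilon$. \qed

\subsection{Proof of Theorem~\ref{thm:general}}
We reduce to bounded matrices by the following lemma, proved in Appendix~\ref{sec:appendix}.

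\begin{lemma}[Truncation]\label{lem:trunc}
Under Assumptions~\ref{as:mass} and~\ref{as:entry}, there are constants $K_n\ge1$ and matrices $X_n'\in\cM$, determined by $X_n$ and real if $X_n$ is real, with the following properties.
\begin{enumerate}
\item The entries of $X_n'$ have modulus at most $b+o(1)$, with a deterministic error term. Its rows and columns have norm at most $K_n$.
\item In probability, $\sigma(X_n-X_n')\to0$ and $K_n^C\gamma(X_n')\to0$ for every fixed $C$.
\end{enumerate}
\end{lemma}

Divide $X_n$ by $\max(1,b)$. Then Assumption~\ref{as:entry} holds at level $1$, and $\sigma(X_n)$ converges in probability to a constant that is at most $1$. It suffices to show that $\P(\rho(PX_n)>1+\varepsilon)\to0$ for every $\varepsilon>0$.

Take $X_n'$ from Lemma~\ref{lem:trunc}, and put
\[
X_n''=X_n'\big/\max\big(1,\ \sigma(X_n'),\ \max_{i,j}|(X_n')_{ij}|\big).
\]
Then $X_n''$ is $K_n$-bounded, $\sigma(X_n'')\le1$, and $\sigma(X_n-X_n'')\to0$ in probability.

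Fix $\theta>0$. Let
\[
r=(1+\varepsilon)^{-1/2},\qquad r'=\frac{1+r}2,\qquad H=\sum_{k\ge1}r^k\sqrt{\frac{6+\log k}k}<\infty .
\]
First choose $A\ge2$ with $H/(A-1)+\sqrt e\,e^{-A}/(1-r')\le\theta$. Then choose $L$ with $e^{3A/L}\le(1+\varepsilon)^{1/2}$.

With probability tending to one, $r\sigma(X_n)\le r'$ and $(4K_nL)^{12L}\gamma(X_n'')\le1$. Condition on such an $X_n$. By \eqref{eq:tight}, Corollary~\ref{cor:second} and Markov's inequality, the bounds
\[
\max_{|z|\le r}|q_{X_n}(z)|\le e^A,\qquad\sum_{k\le L}|T_k(X_n'')|\frac{r^k}k\le A-1
\]
both hold with conditional probability at least $1-\theta$. By Corollary~\ref{cor:stable}, replacing $X_n''$ by $X_n$ changes the last sum by a quantity that tends to zero in probability. Lemma~\ref{lem:zero} now gives $\limsup_n\P(\rho(PX_n)>1+\varepsilon)\le\theta$. As $\theta$ was arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem~\ref{thm:clt}}
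By exchangeability, we may work with $PX_n$.

\smallskip
\textbf{Step 1: Joint convergence of traces.}
Take $X_n'$ from Lemma~\ref{lem:trunc} with $b=0$. It is $K_n$-bounded for large $n$, so Proposition~\ref{prop:moments} applies. In probability, $m_B=\sigma(X_n')^2\to1$ if $|B|=2$, and $m_B\to0$ if $|B|\ne2$. Hence $\E_P\prod_aT_{k_a}(X_n')$ converges in probability to the number of invariant partitions of $S$ into pairs.

In such a partition, each cycle of $\tau$ is paired either with itself or with one other cycle of the same length. A cycle of length $k$ can be paired with itself in one way if $k$ is even, and in no way if $k$ is odd. Two cycles of length $k$ can be paired in $k$ ways. By Wick's formula, the number of invariant pairings is
\[
\E\prod_a\big(\sqrt{k_a}\,g_{k_a}+1_{\{k_a\text{ even}\}}\big).
\]
Apply the method of moments conditionally on $X_n$, along subsequences on which these convergences are almost sure. It follows that $(T_k(X_n'))_k$ converges to $(\sqrt k\,g_k+1_{\{k\text{ even}\}})_k$ in finite-dimensional distributions. By Corollary~\ref{cor:stable}, so does $(T_k(X_n))_k$.

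\smallskip
\textbf{Step 2: Convergence of analytic functions.}
By \eqref{eq:tight} and Montel's theorem, the sequence $q_{X_n}$ is tight among analytic functions on the unit disc. Step 1 and \eqref{eq:newton} identify the limiting law of its Taylor coefficients. Since $\exp(-\sum_{\ell\ge1}z^{2\ell}/2\ell)=\sqrt{1-z^2}$, this proves the first assertion.

Choose $r<1$ with $1/r$ smaller than the radius of convergence of $f$. If $q_{X_n}$ has no zero in $|z|\le r$, then
\[
\sum_if(\lambda_i(PX_n))=-\frac1{2\pi\mathrm i}\oint_{|z|=r}f(1/z)\frac{q_{X_n}'(z)}{q_{X_n}(z)}\,dz .
\]
The limiting function has no zeros. So this identity holds with probability tending to one, and the integral is continuous at the limiting function. The second assertion follows from the continuous mapping theorem. \qed

\section{Proofs for regular digraphs and stochastic matrices}\label{sec:models}

We will use a standard net estimate. If the entries of a real $n\times n$ matrix $G$ are independent and centered, and each lies in an interval of length $1$, then
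\begin{equation}\label{eq:net}
\P(\|G\|>2t)\le81^ne^{-2t^2}.
\end{equation}
Indeed, $\|G\|\le2\max u^TGw$, where $u,w$ range over a $1/4$-net of the unit sphere with at most $9^n$ points. Hoeffding's inequality applies to each $u^TGw$.

\subsection{Proof of Theorem~\ref{thm:digraph}}
Put $p=d/n$ and $X_n=(A_n-pJ)/\sqrt{d(1-p)}$. Replacing $A_n$ by $J-A_n$ replaces $X_n$ by $-X_n$, so we may assume $d\le n/2$. The matrix $X_n$ lies in $\cM$ and has exchangeable rows. Every row and column has norm exactly $1$, and every entry has modulus at most $d^{-1/2}$. Thus $X_n$ is $1$-bounded and $\sigma(X_n)=1$.

The only further input for the upper bound is a rough estimate on the norm, proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:norm}
For all large $n$ and all $1\le d\le n/2$, we have $\P(\|X_n\|>n^{3/8})\le e^{-n}$.
\end{lemma}

Apply Theorem~\ref{thm:rate} conditionally on $X_n$, with $K=1$ and $\kappa=1/8$. Since $PX_n$ has the law of $X_n$, part (1) follows from \eqref{eq:reduce}.

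Now let $d\to\infty$. Assumptions~\ref{as:exch}, \ref{as:mass} and \ref{as:entry} hold with $b=0$, so Theorem~\ref{thm:clt} applies. For the lower bound we use the circular law: if $d\to\infty$ and $d\le n/2$, the empirical spectral distribution of $A_n/\sqrt{d(1-p)}$ converges weakly in probability to the uniform law on the unit disc. This is proved in \cite{Cook} for $d\ge\log^{C_0}n$, with $C_0$ an absolute constant, and in \cite{LLTTY} for $d\le\log^{C}n$, with any fixed $C$. It follows that, for each $\varepsilon>0$, with high probability a positive proportion of the normalized eigenvalues have modulus above $1-\varepsilon$. Together with part (1), this proves part (2). \qed

\subsection{Proof of Theorem~\ref{thm:other}}
All three matrices have exchangeable rows and constant row sums. By \eqref{eq:reduce}, it suffices to check the hypotheses of Theorem~\ref{thm:general} with $b\le1$. We use the following criterion for Assumption~\ref{as:mass}.

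\begin{lemma}\label{lem:criterion}
Suppose that for every $\eta>0$ there is $K$ with the following property. For large $n$, with probability at least $1-\eta$, we can write $X_n=Y+Z$ with $\|Y\|\le K$ and $\sigma(Z)\le\eta$. Then Assumption~\ref{as:mass} holds.
\end{lemma}

\begin{proof}
We have $\|X_n\|\le K+\eta\sqrt n$. A row or column of $X_n$ of norm above $2K$ has norm at most twice that of the same row or column of $Z$. Hence $n^{-1}\sum_{R_i>2K}R_i^2\le8\eta^2$.
\end{proof}

If $s_i$ are the singular values of $X_n$, truncating them at $K$ gives such a decomposition with $\sigma(Z)^2=n^{-1}\sum_i(s_i-K)_+^2$.

\subsubsection{Sums of permutation matrices}
Write $S_n=P_1+\dots+P_d$ and $U_a=P_a-J/n$, and let $X_n=d^{-1/2}\sum_aU_a$. The $U_a$ are independent and centered, with $\|U_a\|\le1$. We have
\[
\|X_n\|_{\HS}^2=n-1+\frac2d\sum_{a<a'}\big(\tr(P_aP_{a'}^T)-1\big).
\]
The summands are centered and uncorrelated, with variance $1$. Hence $\sigma(X_n)\to1$ in probability.

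In the expansion of $\E\tr(X_nX_n^T)^2$, a term vanishes if some index $a$ occurs exactly once. At most $3d^2$ terms remain, so $\E\sum_is_i^4\le3n$. Since $(s-K)_+^2\le s^4/K^2$, Lemma~\ref{lem:criterion} applies.

Each entry of $S_n$ is binomial with parameters $d$ and $1/n$. Passing to subsequences, we may assume that $d$ is bounded or tends to infinity. If $d$ is bounded and $n\ge d$, then $|(X_n)_{ij}|>1$ requires $(S_n)_{ij}\ge2$. The expected number of such entries is at most $d^2$, so we can take $b=1$. If $d\to\infty$, then $\sum_{i,j}\E(X_n)_{ij}^4\le n/d+3=o(n)$, and we can take $b=0$.

\subsubsection{Normalized i.i.d.\ weights}
Let $\Xi_{ij}=(\xi_{ij}-\mu)/(\varsigma\sqrt n)$, and let $D$ be diagonal with $D_{ii}=n\mu/\sum_l\xi_{il}$. When no row sum vanishes,
\[
X_n:=\frac{\mu\sqrt n}{\varsigma}\,\Pi Q_n\Pi=\Pi D\,\Xi\,\Pi .
\]
Put $W_n=\sum_{l\le n}(\xi_{1l}-\mu)$. The variables $W_n^2/n$ are uniformly integrable, by the central limit theorem and the fact that their means equal $\varsigma^2$. Hence $n\P(|W_n|>\delta n)\to0$ for every $\delta>0$, and $\|D-I\|\to0$ in probability. Also $\sigma(\Xi)\to1$ in probability, and $\E\|\Xi-\Pi\Xi\Pi\|_{\HS}^2\le2$. Therefore
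\begin{equation}\label{eq:close}
\sigma(X_n-\Xi)\to0\qquad\text{in probability.}
\end{equation}

Split $\Xi$ into the centered contributions of $\xi_{ij}1_{\{\xi_{ij}\le M\}}$ and $\xi_{ij}1_{\{\xi_{ij}>M\}}$. By \eqref{eq:net}, the first part has norm at most $4M/\varsigma$ with high probability. For the second part, the expectation of $\sigma^2$ tends to zero as $M\to\infty$, uniformly in $n$. In view of \eqref{eq:close}, Lemma~\ref{lem:criterion} applies to $X_n$.

Finally, the expected number of entries of $\Xi$ with modulus above $\delta$ is
\[
n^2\,\P(|\xi_{11}-\mu|>\delta\varsigma\sqrt n)=o(n).
\]
At most $\delta^{-2}\|X_n-\Xi\|_{\HS}^2$ entries of $X_n-\Xi$ have modulus above $\delta$. By \eqref{eq:close}, we can take $b=0$.

\subsubsection{Doubly stochastic matrices}
Let $X_n=\sqrt n(M_n-J/n)$. We use two results of Chatterjee, Diaconis and Sly \cite{CDS}. The variable $n(M_n)_{11}$ converges in law to a standard exponential. The empirical distribution of the singular values $s_i$ of $X_n$ converges weakly in probability to the quarter-circle law on $[0,2]$, whose second moment is $1$.

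The variable $n(M_n)_{11}$ is nonnegative with mean $1$. It is log-concave, being a marginal of the uniform law on a convex body. Its fourth moment is therefore bounded uniformly in $n$. It follows that
\[
\E\sigma(X_n)^2=\E(n(M_n)_{11}-1)^2\to1,\qquad\sum_{i,j}\E(X_n)_{ij}^4=O(1).
\]
The second estimate allows us to take $b=0$.

The quarter-circle law gives $n^{-1}\sum_i\min(s_i^2,9)\to1$ in probability and in $L^1$. Subtracting this from $\sigma(X_n)^2$ shows that $\E\,n^{-1}\sum_i(s_i^2-9)_+\to0$. Thus $\sigma(X_n)\to1$ in probability, and Lemma~\ref{lem:criterion} applies with $K=3$. \qed

\begin{thebibliography}{99}

\bibitem{BHKY} R. Bauerschmidt, J. Huang, A. Knowles and H.-T. Yau. Edge rigidity and universality of random regular graphs of intermediate degree. \emph{Geom. Funct. Anal.} 30, 2020.

\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"i. Circular law theorem for random Markov matrices. \emph{Probab. Theory Related Fields} 152, 2012.

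\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182, 2022.

\bibitem{BQZ} C. Bordenave, Y. Qiu and Y. Zhang. Spectral gap of sparse bistochastic matrices with exchangeable rows. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.

\bibitem{BZ} C. Bordenave and Y. Zhu. A second eigenvalue lower bound for the directed configuration model. arXiv:2611.07104, 2026.

\bibitem{CDS} S. Chatterjee, P. Diaconis and A. Sly. Properties of uniform doubly stochastic matrices. arXiv:1010.6136, 2010.

\bibitem{Cook} N. Cook. The circular law for random regular digraphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem{CGJ} N. Cook, L. Goldstein and T. Johnson. Size biased couplings and the spectral gap for random regular graphs. \emph{Ann. Probab.} 46, 2018.

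\bibitem{Cos} S. Coste. The spectral gap of sparse random digraphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{CLZ} S. Coste, G. Lambert and Y. Zhu. The characteristic polynomial of sums of random permutations and regular digraphs. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{CZ} S. Coste and Y. Zhu. The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs. arXiv:2609.18369, 2026.

\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem{FH} W. Fulton and J. Harris. \emph{Representation Theory: A First Course}. Springer, 1991.

\bibitem{FK} Y. V. Fyodorov and B. A. Khoruzhenko. On absolute moments of characteristic polynomials of a certain class of complex random matrices. \emph{Comm. Math. Phys.} 273, 2007.

\bibitem{HPS} C. Hall, D. Puder and W. F. Sawin. Ramanujan coverings of graphs. \emph{Adv. Math.} 323, 2018.

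\bibitem{He} Y. He. Spectral gap and edge universality of dense random regular graphs. \emph{Comm. Math. Phys.} 405, 2024.

\bibitem{HH} Y. He and J. Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297, 2026.

\bibitem{LLTTY} A. E. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann and P. Youssef. Circular law for sparse random regular digraphs. \emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem{Male} C. Male. Traffic distributions and independence: permutation invariant random matrices and the three notions of independence. \emph{Mem. Amer. Math. Soc.} 267, 2020.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava. Interlacing families IV: bipartite Ramanujan graphs of all sizes. \emph{SIAM J. Comput.} 47, 2018.

\bibitem{Ngu} H. H. Nguyen. Random doubly stochastic matrices: the circular law. \emph{Ann. Probab.} 42, 2014.

\bibitem{Sar} A. Sarid. The spectral gap of random regular graphs. \emph{Random Structures Algorithms}, 2023.

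\bibitem{TY} K. Tikhomirov and P. Youssef. The spectral gap of dense random regular graphs. \emph{Ann. Probab.} 47, 2019.

\bibitem{ZZ} X. Zhu and Y. Zhu. Central limit theorems for linear spectral statistics of inhomogeneous random graphs with graphon limits. arXiv preprint, December 2024.

\end{thebibliography}

\appendix

\section{Proof of auxiliary lemmas}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:zero}}
The entire function
\[
g(z)=\det(I-zY)\exp\Big(\sum_{k\le L}\tr Y^k\,\frac{z^k}k\Big)-1
\]
vanishes to order at least $L+1$ at the origin. On $|z|\le r$ its modulus is at most $e^{2A}+1\le e^{3A}$. By the Schwarz lemma, $|g(z)|\le e^{3A}(|z|/r)^L$ on this disc. So $|g(z)|<1$ for $|z|<re^{-3A/L}$, and $\det(I-zY)$ has no zero there. The zeros of $\det(I-zY)$ are the reciprocals of the nonzero eigenvalues of $Y$. \qed

\subsection{Proof of Lemma~\ref{lem:trunc}}
Choose $\delta_n\to0$ so slowly that the number $N_n$ of entries with modulus above $b+\delta_n$ satisfies $N_n/n\to0$ in probability. Then
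\[
u_n=\gamma(X_n)+\sqrt{N_n/n}\to0\qquad\text{in probability.}
\]
Choose constants $\omega_n\ge1$ with $\omega_n\to\infty$ and $\omega_nu_n\to0$ in probability, and put $H_n=1+\log\omega_n$. Since $u_n\ge n^{-1/2}$, we have $H_n=o(\sqrt n)$.

Let $Y$ be obtained from $X_n$ by setting to zero all rows and columns of norm above $H_n$. Let $Z$ be obtained from $Y$ by setting to zero all entries with modulus above $b+\delta_n$. Define $X_n'=\Pi Z\Pi$ and $K_n=2H_n$.

Since $H_n\to\infty$, Assumption~\ref{as:mass} gives $\sigma(X_n-Y)\to0$ in probability. The entries of $Y$ have modulus at most $H_n$, so $\sigma(Y-Z)\le H_nu_n$. As $X_n-X_n'=\Pi(X_n-Z)\Pi$, we obtain $\sigma(X_n-X_n')\to0$ in probability. Next,
\[
\|X_n'\|\le\|Z\|\le\|X_n\|+\|Y-Z\|_{\HS},
\]
so $\gamma(X_n')\le2H_nu_n$. This proves (2).

Every row and column of $Z$ has norm at most $H_n$, and hence mean at most $H_n/\sqrt n$ in modulus. The entries of $X_n'$ and $Z$ therefore differ by at most $3H_n/\sqrt n$. A row of $\Pi Z$ is a row of $Z$ minus the average of all rows, so it has norm at most $2H_n$. Multiplying by $\Pi$ on the right does not increase this norm. The same argument applies to columns, which proves (1). \qed

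\subsection{Proof of Lemma~\ref{lem:norm}}
We always have $\|A_n-pJ\|=\|\Pi A_n\Pi\|\le d$, so $\|X_n\|\le\sqrt{2d}$. This suffices when $d\le n^{2/3}$.

Suppose $d>n^{2/3}$. Let $G$ have independent Bernoulli$(p)$ entries, and let $\mathcal R$ be the event that all its row and column sums equal $d$. Conditionally on $\mathcal R$, the matrix $G$ has the law of $A_n$. We claim that
\begin{equation}\label{eq:regular}
\P(\mathcal R)\ge(n+1)^{-2n-2}.
\end{equation}
The total number of ones in $G$ has mode $nd$, so it equals $nd$ with probability at least $(n+1)^{-2}$. Given this total, $G$ is uniform, and there are at most $(n+1)^{2n}$ possible lists of row and column sums. It remains to check that the constant list is a most likely one.

Suppose that two row sums differ by at least $2$. Fix all other rows and all column sums. The two rows are then determined outside the $w$ columns in which they have exactly one $1$ between them. If the heavier row has $u$ ones in these columns, there are $\binom wu$ completions, and $u\ge w-u+2$. Moving one unit from the larger row sum to the smaller gives $\binom w{u-1}\ge\binom wu$ completions. Repeating this for rows and then for columns leads to the constant list, and never decreases the number of matrices. This proves \eqref{eq:regular}.

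By \eqref{eq:net} with $t^2=2n\log n$, for large $n$,
\[
\P\big(\|A_n-pJ\|>2\sqrt{2n\log n}\big)\le(n+1)^{2n+2}\,81^n\,n^{-4n}\le e^{-n}.
\]
Outside this event, $\|X_n\|\le4\sqrt{n\log n/d}\le n^{3/8}$. \qed

\end{document}
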